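\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\ax}{\operatorname{ax}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{On the Nonlinear Roth Theorem in Finite Commutative Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every large $N$, every subset of $\Z/N\Z$ with at least $N^{1-1/(\log\log N)^C}$ elements contains a configuration $\{x,x+y,x+y^2\}$ with $y\neq0$. For squarefree $N$, the three points may be taken distinct. Behrend's construction rules out any such bound for arithmetic progressions.

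The main difficulty is posed by moduli with many small prime factors. We treat them by an analytic substitute for the slice rank method, which works over $\C$ and can therefore combine different characteristics. It yields two further results.
\begin{enumerate}
\item In a finite commutative ring with $n$ maximal ideals in which, for example, $-2$ is the square of a unit, sets without a nontrivial configuration $\{x,x+y,x+y^2\}$ have density $O(e^{-cn})$, with absolute constants.
\item For fixed $p$, a power saving holds in $(\Z/p\Z)^n$ for a class of polynomial progressions of unbounded length. For $p\geq5$ this class includes $\{x,x+y,x+y^2,x+y^3\}$.
\end{enumerate}
\end{abstract}

\section{Introduction}

\subsection{An almost power saving for every modulus}

Throughout, rings are finite and commutative with unity, and $\Z_N=\Z/N\Z$. As in \cite{bb}, a configuration $\{x,x+P_1(y),\ldots,x+P_m(y)\}$ is \emph{nontrivial} if it has $m+1$ elements. The polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{bl} implies that, for large $N$, dense subsets of $\Z_N$ contain a nontrivial configuration $\{x,x+y,x+y^2\}$. When $N$ is prime, Bourgain and Chang \cite{bc} showed that $N^{1-c}$ elements are enough. Our main theorem comes close to this for composite moduli.

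\begin{theorem}\label{main}
There exists $C>0$ such that, for every sufficiently large squarefree $N$, every $A\subset\Z_N$ with
\begin{equation}\label{mainbound}
|A|\ \geq\ N^{1-1/(\log\log N)^C}
\end{equation}
contains a nontrivial configuration $\{x,x+y,x+y^2\}$. If no prime factor of $N$ is congruent to $7$ modulo $8$, then \eqref{mainbound} may be replaced by $|A|\geq N^{1-c/\log\log N}$ for an absolute constant $c>0$.
\end{theorem}

\begin{cor}\label{allN}
There exists $C>0$ such that, for every sufficiently large integer $N$, every $A\subset\Z_N$ satisfying \eqref{mainbound} contains $x$, $x+y$ and $x+y^2$ for some $x,y\in\Z_N$ with $y\neq0$.
\end{cor}

We make some remarks on these statements.
\begin{enumerate}
\item The best published bound known to us that applies to all $N$ is $N/(\log N)^c$. It is inherited from the theorem of Peluse and Prendiville \cite{pp} over the integers.
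\item Behrend's construction \cite{behrend} gives subsets of $\Z_N$ of size $N\exp(-O(\sqrt{\log N}))$ without nontrivial three-term arithmetic progressions. By Corollary~\ref{allN}, nothing comparable exists for $\{x,x+y,x+y^2\}$ modulo any large $N$. The known constructions for this configuration have size $N^{1-c}$; see \cite{younis}.
\item We expect that $N^{1-c}$ elements suffice, but we do not prove this. Our method saves at most a bounded factor for each small prime dividing $N$. It also gives no new bound for subsets of $\{1,\ldots,N\}$, because the values of $y$ that it produces are in general much larger than $\sqrt N$.
\item The proof of Theorem~\ref{main} gives $C=302$. We have not tried to optimize this value.
\end{enumerate}

\subsection{Motivation: Which rings admit a ``zero density'' theorem?}

Peluse \cite{peluse} extended the theorem of Bourgain and Chang to all linearly independent families of polynomials with zero constant term, over finite fields of large characteristic. Bergelson and Best \cite{bb} then treated arbitrary finite commutative rings $R$. Their error term is a negative power of the least prime factor of the characteristic. In \cite[Section 1.2]{bb} they ask for which collections of rings every set of size $|R|^{1-\gamma}$ contains a nontrivial configuration. They give an affirmative answer when the least prime factor is at least a fixed power of $|R|$.

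That hypothesis bounds the number of maximal ideals of $R$. At the other extreme is $\Z_N$ with $N$ the product of the first $n$ primes. There the Fourier-analytic errors from the different primes accumulate. The polynomial method of Croot--Lev--Pach and Ellenberg--Gijswijt \cite{clp,eg} copes with many factors, but it needs a common characteristic.

This case is already delicate for the two-point configuration $\{x,x+y^2\}$; see \cite{gab,fg}. For that configuration, the bound of Green and Sawhney \cite{gs} was recently improved to a power saving over the integers in \cite{oai}. That proof uses the fact that a positive proportion of pairs in $\Z_p$ differ by a square. Only a proportion $1/p$ of triples have the form $(x,x+y,x+y^2)$, and we take a different route.

Write $\delta(R)$ for the largest density $|A|/|R|$ of a set $A\subset R$ containing no nontrivial configuration $\{x,x+y,x+y^2\}$. The heart of Theorem~\ref{main} is that each maximal ideal contributes a definite saving to $\delta(R)$.

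\begin{theorem}\label{rings}
There is an absolute constant $c>0$ with the following property. Let $j$ be a positive integer, and let $R$ be a ring with $n$ maximal ideals in which $-j(j+1)$ is the square of a unit. Then
\[
\delta(R)\ \leq\ 108\,(n+1)\exp(-cn/j^9).
\]
\end{theorem}

The bound does not depend on the residue fields or on the nilpotent elements of $R$. The corresponding statement for three-term arithmetic progressions is false. To see this, apply Behrend's construction modulo the product of the first $n$ primes congruent to $1$ modulo $8$.

In a fixed characteristic, the method reaches longer configurations.

\begin{definition}\label{triangular}
Let $m\geq2$, let $p$ be prime, and let $\mathbf P=\{P_1,\ldots,P_m\}\subset\Z[y_1,\ldots,y_d]$ have zero constant terms. We call $\mathbf P$ \emph{triangular modulo $p$} if $0,P_1,\ldots,P_m$ can be listed as $F_1,\ldots,F_{m+1}$ so that, for each $t\leq m$, some $v_t\in\Z_p^d$ satisfies
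\[
F_t(v_t)\ \neq\ F_{t+1}(v_t)=\cdots=F_{m+1}(v_t).
\]
\end{definition}

\begin{theorem}\label{long}
Let $\mathbf P$ be triangular modulo $p$. There exists $c>0$ such that, for all sufficiently large $n$ and every ring $R$ of characteristic $p$ with $n$ maximal ideals, every $A\subset R$ with $|A|\geq e^{-cn}|R|$ contains a nontrivial configuration $\{x,x+P_1(y),\ldots,x+P_m(y)\}$.
\end{theorem}

For $R=\Z_p^n$ this is a power saving. It answers the question of Bergelson and Best affirmatively for these families and the rings $\Z_p^n$ with $n$ large. Here are two examples.
\begin{enumerate}
\item The family $\{y,y^2,y^3\}$ is triangular for $p\geq5$. Use the list $0,y^2,y,y^3$ and the points $1,-1,2$.
\item The falling factorials $P_t(y)=y(y-1)\cdots(y-t+1)$, $1\leq t\leq m$, are triangular for $p>m$. Use the list $P_1,\ldots,P_m,0$ and the points $v_t=t$.
\end{enumerate}

\subsection{Heuristic: Where does the saving in Theorem~\ref{rings} come from?}

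Let $s^2=-j(j+1)$. In each local factor of $R$, we use only the five values $y=0,1,-j,s,-s$. The value $y=0$ gives the diagonal trilinear form, and we view the others as perturbations of it.

The value $y=1$ gives the shape $(0,1,1)$, in which only the first point is displaced from the others. A linear change of variables in the first slot removes this perturbation. In doing so it creates new shapes, since the first point may now be moved back by any positive integer. The shape $(0,-j,j^2)$ thus gives rise to $(-j,-j,j^2)$, in which only the third point is displaced, by $j(j+1)$. We remove this by a change of variables in the third slot. That turns the shapes $(0,\pm s,-j(j+1))$ into $(0,\pm s,0)$.

The first two changes of variables are triangular and preserve volume. The last two displacements are opposite to each other, so the change of variables that removes them does not preserve volume. Over $n$ factors the discrepancy is exponential in $n$, and this is incompatible with the form being diagonal on a large set.

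\subsection{Outline and discussion of the proofs}

If a set $B$ contains no configurations, then a suitably weighted counting form restricts to the diagonal form on $B$. Tao's formulation \cite{tao} of the polynomial method uses the fact that a diagonal form cannot vanish on a product of subspaces of small codimension. We use a metric version: it cannot have small norm on such a product.

We then find subspaces on which the counting form has exponentially small norm. Rescaling each slot and discarding a large-deviation set has precedents in the instability bound of \cite{bccgnsu} and in the quantum functionals of \cite{cvz}. Our departure is to measure the rescaled form in the multilinear operator norm. Near the diagonal form, this norm ignores shapes in which two or more points are displaced. It charges only a second-order amount for the remaining shapes (Lemma~\ref{peak}). Consequently our forms need not have small slice rank. In this respect the argument differs from the recent slice rank proof of the Erd\H{o}s--Szemer\'edi sunflower conjecture \cite{bhl}.

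To deduce Theorem~\ref{main}, we need two more ingredients. Linnik's large sieve argument shows that almost all small primes admit a small $j$. Large primes are handled by a version of the Cauchy--Schwarz argument of \cite{bc} together with a density increment.

\subsection{Organization of the article}

Section~\ref{prelim} contains preliminaries. Section~\ref{criterion} proves the general criterion, Proposition~\ref{key}. We apply it in Section~\ref{sec:rings} to prove Theorem~\ref{rings} and in Section~\ref{sec:long} to prove Theorem~\ref{long}. Section~\ref{large} treats large primes. Section~\ref{final} proves Theorem~\ref{main} and Corollary~\ref{allN}.

\section{Preliminaries}\label{prelim}

\subsection{Fourier-analytic preliminaries}

Fix $k\geq3$ and let $\Gamma=C_1\times\cdots\times C_k$, where each $C_i$ is a cyclic group, possibly trivial or infinite. For $a\in\Gamma$, let $\pi_ia\in\Gamma$ be obtained by setting all coordinates except the $i$th to zero. On $\Gamma^n$, the map $\pi_i$ acts in each of the $n$ factors. Call $a\in\Gamma$ \emph{axial} if it has exactly one nonzero coordinate.

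We write elements of the convolution algebra $\ell^1(\Gamma)$ as series $Q=\sum_aQ_aX_1^{a_1}\cdots X_k^{a_k}$, with norm $\norm Q_1=\sum_a|Q_a|$. Set
\[
\ax(Q)\ :=\ \sum_{a\text{ axial}}|Q_a|.
\]
Let $E_iQ$ be the constant term of $Q$ with respect to all variables except $X_i$. The axial terms of $Q$ are exactly the nonconstant terms of $E_1Q,\ldots,E_kQ$.

An element $g\in\ell^1(C_i)$ defines a continuous function $g(\chi)=\sum_ag_a\chi(a)$ on the dual group of $C_i$. If $g$ is invertible, its logarithmic Mahler measure is
\[
\mu(g)\ :=\ \int\log|g(\chi)|\,d\chi,
\]
where $d\chi$ is Haar probability measure. For $C_i=\Z$ and $|\beta|<1$, we have $\mu(1-\beta X_i)=0$.

Now suppose that $\Gamma$ is finite. In this subsection and in Section~\ref{criterion}, $\norm f$ denotes the $\ell^2$ norm for counting measure. For $f_1,\ldots,f_k:\Gamma^n\to\C$, define
\begin{equation}\label{form}
T_Q^n(f_1,\ldots,f_k)\ :=\ \sum_{a\in\Gamma^n}\Big(\prod_{\nu=1}^nQ_{a_\nu}\Big)\sum_{x\in\Gamma^n}\prod_{i=1}^kf_i(x+\pi_ia).
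\end{equation}
Each inner sum has modulus at most $\prod_i\norm{f_i}$.

For $g\in\ell^1(C_i)$, define $g^{\otimes n}f(x)=\sum_{a\in C_i^n}(\prod_\nu g_{a_\nu})f(x+a)$. This operator multiplies the character $(\chi_1,\ldots,\chi_n)$ of $\Gamma^n$ by $\prod_\nu g(\chi_\nu)$. Expanding the definitions shows that, for $g_i\in\ell^1(C_i)$,
\begin{equation}\label{absorb}
T^n_{Qg_1\cdots g_k}(f_1,\ldots,f_k)\ =\ T^n_Q(g_1^{\otimes n}f_1,\ldots,g_k^{\otimes n}f_k).
\end{equation}

Let $|Q|$ be the series with coefficients $|Q_a|$. Define $\norm Q_*$ as the supremum of $T^1_{|Q|}(f_1,\ldots,f_k)$ over nonnegative $f_i$ with $\norm{f_i}=1$. This quantity is subadditive and at most $\norm Q_1$. The next lemma is the known multiplicativity of the injective norm for nonnegative tensors; see \cite{zch}.

\begin{lemma}\label{mult}
We have $|T_Q^n(f_1,\ldots,f_k)|\leq\norm Q_*^n\prod_i\norm{f_i}$.
\end{lemma}

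\begin{proof}
We induct on $n$, the case $n=1$ being the definition. Write $x=(x',x'')$ and $a=(a',a'')$ in $\Gamma^{n-1}\times\Gamma$, and set $h_i(x'')=\norm{f_i(\cdot,x'')}$. For fixed $x''$ and $a''$, the sum over $x'$ and $a'$ in \eqref{form} has modulus at most
\[
|Q_{a''}|\,\norm Q_*^{n-1}\prod_ih_i(x''+\pi_ia'').
\]
Now sum over $x''$ and $a''$, and use $\norm{h_i}=\norm{f_i}$.
\end{proof}

\subsection{Ring-theoretic preliminaries}

A ring with $n$ maximal ideals is a product of $n$ local rings. For any rings $R$ and $R'$, we have
\begin{equation}\label{factor}
\delta(R\times R')\ \leq\ \delta(R).
\end{equation}
Indeed, taking $y\in R\times\{0\}$ shows that, if $A\subset R\times R'$ has no nontrivial configuration, then neither does any of its slices parallel to $R$.

For an odd prime $p$, let $j(p)$ be the least positive integer $j$ such that $-j(j+1)$ is a nonzero square modulo $p$.

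\begin{lemma}\label{sieve}
The number $j(p)$ exists, and $j(p)\leq3$ unless $p\equiv7\bmod8$. As $P\to\infty$, at most $P^{1/15+o(1)}$ odd primes $p\leq P$ satisfy $j(p)>(\log P)^{30}$.
\end{lemma}

\begin{proof}
Suppose $p\equiv1\bmod4$. Since $2\cdot6\cdot12$ is a square, one of $2,6,12$ is a nonzero square modulo $p$. Hence $j(p)\leq3$.

Suppose $p\equiv3\bmod4$, and let $n_p$ be the least quadratic nonresidue. Then $-(n_p-1)n_p$ is a nonzero square, so $j(p)<n_p$. If $p\equiv3\bmod8$, then $n_p=2$.

Let $K=(\log P)^{30}$, and let $\mathcal P$ be the set of odd primes $p\leq P$ with $j(p)>K$. Let $\mathcal N$ be the set of positive integers up to $P^2$ with no prime factor exceeding $K$. For large $P$ and $p\in\mathcal P$, we have $n_p>K$, so $\mathcal N$ misses at least half of the classes modulo $p$.

The large sieve \cite[Section 7.4]{ik} states that a set $\mathcal N\subset\{1,\ldots,H\}$ missing $w(p)$ classes modulo each prime $p\leq P$ satisfies
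\[
|\mathcal N|\sum_{p\leq P}\frac{w(p)}{p-w(p)}\ \leq\ H+P^2.
\]
Thus $|\mathcal P|\leq2P^2/|\mathcal N|$. Put $u=\lfloor2\log P/\log K\rfloor$. Counting products of $u$ primes up to $K$, and using $\pi(K)\geq K/\log K$, gives
\[
|\mathcal N|\ \geq\ \frac{\pi(K)^u}{u!}\ \geq\ \Big(\frac K{2\log P}\Big)^u\ =\ P^{2-1/15-o(1)}.\qedhere
\]
\end{proof}

\section{An analytic substitute for slice rank}\label{criterion}

Let $\Gamma=C_1\times\cdots\times C_k$ be as in Section~\ref{prelim}. A set $B\subset\Gamma^n$ is \emph{periodic} if it is invariant under $M\Gamma^n$ for some positive integer $M$. Its \emph{density} is then its density in $\Gamma^n/M\Gamma^n$.

Given $W\in\ell^1(\Gamma)$, say that $B$ is \emph{$W$-free} if there are no $x\in\Gamma^n$ and nonzero $a\in(\supp W)^n$ such that $x+\pi_ia\in B$ for every $i$.

\begin{prop}\label{key}
Let $W\in\ell^1(\Gamma)$ be finitely supported, with $W_0=1$. For $1\leq i\leq k$, let $g_i$ be an invertible element of $\ell^1(C_i)$ with $\big|\log|g_i(\chi)|\big|\leq b$ for all $\chi$, where $b\geq1$. Set
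\[
Q:=\frac W{g_1\cdots g_k},\qquad\kappa:=-\sum_{i=1}^k\mu(g_i),
\]
and suppose that
\begin{equation}\label{hyp}
Q_0=1,\qquad\norm{Q-1}_1\leq\frac{2^{-k}}{100},\qquad2\ax(Q)^2<\kappa.
\end{equation}
Then every periodic $W$-free subset of $\Gamma^n$ has density at most
\[
4k^3\exp\Big(-\frac{n\kappa^2}{128k^2b^2}\Big).
\]
\end{prop}

The proof combines an upper bound and a lower bound for the norm of the form $T^n_W$.

\subsection{The norm of a nearly diagonal form}

\begin{lemma}\label{peak}
Suppose that $\Gamma$ is finite, $Q_0=1$ and $\norm{Q-1}_1\leq\varepsilon:=2^{-k}/100$. Then
\[
\norm Q_*\ \leq\ 1+\ax(Q)^2.
\]
\end{lemma}

\begin{proof}
Let $f_1,\ldots,f_k\geq0$ have norm $1$, and put $I_a=\sum_x\prod_if_i(x+\pi_ia)$. Then $I_a\leq1$, and we must bound $\sum_a|Q_a|I_a$. If $I_0\leq1-\varepsilon$, this sum is at most $1$. Assume therefore that $I_0>1-\varepsilon$.

H\"older's inequality gives $\sum_x\prod_if_i(x)^{2/k}\leq1$, so $I_0\leq\max_x\prod_if_i(x)^{1-2/k}$. Since $k\geq3$, there is a point $x_0$ with $\prod_if_i(x_0)\geq(1-\varepsilon)^3$. Write
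\[
f_i=f_i(x_0)1_{x_0}+r_i,\qquad\sigma:=\sum_i\norm{r_i}^2.
\]
We have $\prod_if_i(x_0)=\prod_i(1-\norm{r_i}^2)^{1/2}\leq e^{-\sigma/2}$. Hence $\sigma\leq7\varepsilon<1/100$, and
\[
I_0\ \leq\ e^{-\sigma/2}+\prod_i\norm{r_i}\ \leq\ e^{-\sigma/2}+\sigma^{3/2}\ \leq\ 1-\sigma/3.
\]

For $a\neq0$, expand $I_a$ into $2^k$ terms using this decomposition.
\begin{enumerate}
\item A term containing at least two of the $r_i$ is at most $\sigma$.
\item The term containing no $r_i$ vanishes, because the points $\pi_1a,\ldots,\pi_ka$ are not all equal.
\item The term containing only $r_i$ vanishes unless the $k-1\geq2$ points $\pi_la$, $l\neq i$, coincide. These points lie in different coordinate subgroups, so they must then all be zero. Thus such a term survives only for axial $a$ and for one value of $i$, and it is at most $\sqrt\sigma$.
\end{enumerate}
Therefore
\[
\sum_a|Q_a|I_a\ \leq\ 1-\frac\sigma3+2^k\varepsilon\sigma+\ax(Q)\sqrt\sigma\ \leq\ 1-\frac\sigma4+\ax(Q)\sqrt\sigma\ \leq\ 1+\ax(Q)^2.\qedhere
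\]
\end{proof}

\subsection{Diagonal forms on large subspaces}

\begin{lemma}\label{diag}
Let $B$ be a nonempty finite set, and let $V_1,\ldots,V_k\subset\C^B$ be subspaces of codimension at most $D$. If $|B|\geq4k^3D$, then there exist $f_i\in V_i$ with $\norm{f_i}\leq1$ and
\[
\Big|\sum_{x\in B}f_1(x)\cdots f_k(x)\Big|\ \geq\ \frac12.
\]
\end{lemma}

\begin{proof}
Let $\Pi_i$ be the orthogonal projection onto $V_i$. Then $\sum_{x\in B}\norm{1_x-\Pi_i1_x}^2=\operatorname{codim}V_i\leq D$. Hence some $x\in B$ satisfies
\[
\sum_i\norm{1_x-\Pi_i1_x}^2\ \leq\ \frac{kD}{|B|}\ \leq\ \frac1{4k^2}.
\]
Take $f_i=\Pi_i1_x$. The diagonal form equals $1$ at $(1_x,\ldots,1_x)$. Replacing the arguments by the $f_i$ one at a time changes its value by at most $1/(2k)$ at each step.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

\begin{proof}
Since $0<\kappa\leq kb$ and $b\geq1$, the claimed bound exceeds $1$ when $n\kappa\leq3$. Assume that $n\kappa>3$, and put $\eta=\kappa/(8k)$. Let $B$ be a nonempty periodic $W$-free set.

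We first pass to a finite group. Let $M$ be a large multiple of the period of $B$ and of the orders of the finite $C_i$, and set $G=\Gamma/M\Gamma$. Reduction modulo $M$ is an algebra homomorphism $\ell^1(\Gamma)\to\ell^1(G)$, which we denote by a bar.

Write $Q=Q'+Q''$, where $Q'$ consists of the terms with $|a_i|<M/2$ for every infinite $C_i$. Reduction is injective on these exponents and preserves which of their coordinates vanish. By Lemma~\ref{peak} and \eqref{hyp}, for large $M$,
\begin{equation}\label{Qbound}
\norm{\overline Q}_*\ \leq\ 1+\ax(Q)^2+\norm{Q''}_1\ \leq\ e^{\kappa/2}.
\end{equation}
Also, for large $M$, the mean of $\log|g_i(\chi)|$ over the characters of $C_i/MC_i$ is at most $\mu(g_i)+\eta$, since this mean is a Riemann sum for $\mu(g_i)$.

Call a character $(\chi_1,\ldots,\chi_n)$ of $G^n$ \emph{$i$-exceptional} if
\[
\sum_{\nu=1}^n\log|g_i(\chi_\nu)|\ >\ n(\mu(g_i)+2\eta).
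\]
For a uniformly random character, the summands are independent and lie in $[-b,b]$. By Hoeffding's inequality, the number of $i$-exceptional characters is at most
\[
D\ :=\ |G|^n\exp(-n\eta^2/2b^2).
\]
Let $\overline B\subset G^n$ be the image of $B$. Let $V_i$ be the space of functions supported on $\overline B$ that are orthogonal to every $i$-exceptional character. It has codimension at most $D$ in $\C^{\overline B}$.

Take $f_i\in V_i$ with $\norm{f_i}\leq1$. By Parseval's identity, $\norm{\overline g_i^{\otimes n}f_i}\leq\exp(n(\mu(g_i)+2\eta))$. Combining \eqref{absorb}, Lemma~\ref{mult} and \eqref{Qbound}, we obtain
\[
|T^n_{\overline W}(f_1,\ldots,f_k)|\ \leq\ \exp\big(n(\kappa/2-\kappa+2k\eta)\big)\ =\ e^{-n\kappa/4}\ <\ \frac12.
\]
On the other hand, expand $T^n_{\overline W}$ as a sum over $a\in(\supp W)^n$. Since $B$ is periodic and $W$-free, only $a=0$ contributes. As $W_0=1$, this gives
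\[
T^n_{\overline W}(f_1,\ldots,f_k)\ =\ \sum_{x\in\overline B}f_1(x)\cdots f_k(x).
\]
Lemma~\ref{diag} now forces $|\overline B|<4k^3D$, which is the desired bound.
\end{proof}

\section{Proof of Theorem~\ref{rings}}\label{sec:rings}

\subsection{The weights}

Take $k=3$ and $\Gamma=\Z^3$, and call the three variables $X,Y,Z$. Set
\[
\beta=\frac j{j+1},\qquad\gamma=\frac{10^{-4}}{j+1},
\]
and define
\begin{gather*}
W=1-\beta X-\gamma\beta^{-j}X^{-j}Z-\gamma(Y+Y^{-1})Z^{-1},\\
g_1=1-\beta X,\qquad g_2=1-\gamma^2(Y+Y^{-1}),\qquad g_3=1-\gamma Z.
\end{gather*}
Each $g_i$ is inverted by a geometric series.

\begin{lemma}\label{weights}
Every periodic $W$-free subset of $(\Z^3)^n$ has density at most $108\exp(-cn/j^9)$, where $c>0$ is absolute.
\end{lemma}

\begin{proof}
We check \eqref{hyp} for $Q=W/(g_1g_2g_3)$. We have $\norm{1/g_1}_1=j+1$ and $\beta^{-j}<3$, so $\norm{W/g_1-1}_1\leq5\cdot10^{-4}$. Consequently
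\[
\norm{Q-1}_1\ \leq\ \frac{1+5\cdot10^{-4}}{(1-2\gamma^2)(1-\gamma)}-1\ <\ \frac1{800}.
\]

Next we compute the axial terms. The constant terms of $X^{-j}/g_1$, $Z^{-1}/g_3$ and $Z/g_3$ are $\beta^j$, $\gamma$ and $0$, respectively. Both $1/g_1$ and $1/g_3$ have constant term $1$. Let $c_0$ and $c_1$ be the constant terms of $1/g_2$ and $(Y+Y^{-1})/g_2$. Then
\[
|c_1|\ \leq\ 2\norm{1/g_2-1}_1\ \leq\ 5\gamma^2.
\]
Taking constant terms in each of the summands of $W$ gives
\begin{align*}
E_1Q&=\frac{c_0g_1-\gamma^2c_1}{g_1}=c_0-\frac{\gamma^2c_1}{g_1},\\
E_2Q&=\frac{1-\gamma^2(Y+Y^{-1})}{g_2}=1,\\
E_3Q&=\frac{c_0(1-\gamma Z)-\gamma c_1Z^{-1}}{g_3}=c_0-\frac{\gamma c_1Z^{-1}}{g_3}.
\end{align*}
The second line shows that $Q_0=1$. The other two show that
\[
\ax(Q)\ \leq\ \gamma^2|c_1|(j+1)+\frac{\gamma|c_1|}{1-\gamma}\ \leq\ 6\gamma^3.
\]

Finally, $\mu(g_1)=\mu(g_3)=0$. Pairing $\theta$ with $\theta+\pi$ gives
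\[
\kappa=-\mu(g_2)=-\frac1{4\pi}\int_0^{2\pi}\log(1-4\gamma^4\cos^2\theta)\,d\theta\ \geq\ \gamma^4.
\]
Thus $2\ax(Q)^2\leq72\gamma^6<\kappa$. Proposition~\ref{key} applies with $b=1+\log(j+1)$, and $\kappa^2/b^2$ is at least an absolute constant times $j^{-9}$.
\end{proof}

\subsection{Passage to the ring}

\begin{proof}[Proof of Theorem~\ref{rings}]
Write $R=R_1\times\cdots\times R_n$ with each $R_\nu$ local. Choose units $s_\nu\in R_\nu$ with $s_\nu^2=-j(j+1)$. In particular, $j$ and $j+1$ are units. For $x=(x_{\nu,i})\in(\Z^3)^n$, define
\[
\phi(x)=\big(-x_{\nu,1}+s_\nu x_{\nu,2}+j(j+1)x_{\nu,3}\big)_{\nu=1}^n\in R,\qquad
\ell(x)=\sum_{\nu=1}^n(x_{\nu,1}+x_{\nu,3})\in\Z.
\]
Both maps are additive homomorphisms.

Let $A\subset R$ contain no nontrivial configuration $\{x,x+y,x+y^2\}$. By averaging, there exist $r\in R$ and an integer $\ell_0$ such that the periodic set
\[
B\ :=\ \{x\in(\Z^3)^n:\ r+\phi(x)\in A,\ \ell(x)\equiv\ell_0\bmod(n+1)\}
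\]
has density at least $|A|/((n+1)|R|)$. By Lemma~\ref{weights}, it suffices to show that $B$ is $W$-free.

Suppose that $a\in(\supp W)^n$ and that $x+\pi_ia\in B$ for $i=1,2,3$. Put $z_i=r+\phi(x+\pi_ia)\in A$. The following table gives the $\nu$th components of $z_2-z_1$ and $z_3-z_1$, and the contribution of $a_\nu$ to $\ell(\pi_1a)-\ell(\pi_3a)$.
\[
\begin{array}{c|ccc}
\text{monomial of }a_\nu&z_2-z_1&z_3-z_1&\ell(\pi_1a)-\ell(\pi_3a)\\\hline
1&0&0&0\\
X&1&1&1\\
X^{-j}Z&-j&j^2&-j-1\\
Y^{\pm1}Z^{-1}&\pm s_\nu&-j(j+1)&1
\end{array}
\]
In every row the second entry is the square of the first. Hence $(z_1,z_2,z_3)=(z_1,z_1+y,z_1+y^2)$ for some $y\in R$.

If the monomial $X^{-j}Z$ occurred at some $\nu$, then $y$, $y^2$ and $y^2-y$ would be units in $R_\nu$. The configuration would then be nontrivial, so this monomial does not occur. It follows that $\ell(\pi_1a)-\ell(\pi_3a)$ is the number of $\nu$ with $a_\nu\neq0$. This number is at most $n$, and it is divisible by $n+1$ by the definition of $B$. Hence $a=0$.
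\end{proof}

\section{Proof of Theorem~\ref{long}}\label{sec:long}

\begin{proof}
Let $F_t$ and $v_t$ be as in Definition~\ref{triangular}, and put $u_t=F_t(v_t)-F_{m+1}(v_t)\in\Z_p\setminus\{0\}$. For $1\leq s<t\leq m$, choose $h_{ts}\in\{1,\ldots,p\}$ with
\[
F_s(v_t)-F_{m+1}(v_t)\ =\ -h_{ts}u_s.
\]
Take $k=m+1$, with $C_1=\cdots=C_{m-1}=\Z$, $C_m=\Z_p$ and $C_{m+1}=\{0\}$. For parameters $\gamma_t\in(0,1)$, $t\leq m$, set
\[
H_t=\gamma_tX_t\prod_{s<t}(\gamma_sX_s)^{-h_{ts}},\qquad W=1-\sum_{t=1}^mH_t,\qquad g_t=1-\gamma_tX_t,\qquad g_{m+1}=1.
\]
Choose $\gamma_1,\gamma_2,\ldots,\gamma_m$ in this order, each sufficiently small in terms of the earlier ones. We can then make every $\norm{H_t}_1$ as small as we wish. Hence $Q=W/(g_1\cdots g_m)$ satisfies the second condition in \eqref{hyp}, and it continues to do so as $\gamma_m\to0$.

We now compute the axial terms. For $s<m$ and $h\geq0$, the constant term of $(\gamma_sX_s)^{-h}/g_s$ is $1$, and that of $X_s/g_s$ is $0$. Since $X_m^p=1$, the constant term of $1/g_m$ is $\theta:=(1-\gamma_m^p)^{-1}$, and that of $\gamma_mX_m/g_m$ is $\theta\gamma_m^p$. In particular, $H_s$ contributes nothing to $E_tQ$ when $s<m$ and $s\neq t$. We obtain
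\[
E_mQ=1,\qquad E_tQ=\theta-\theta\gamma_m^p\,\frac{(\gamma_tX_t)^{-h_{mt}}}{g_t}\quad(t<m).
\]
Thus $Q_0=1$ and $\ax(Q)=O(\gamma_m^p)$, with an implied constant that is independent of $\gamma_m\leq1/2$. Moreover,
\[
\kappa=-\mu(g_m)=-\frac1p\log(1-\gamma_m^p)\ \geq\ \frac{\gamma_m^p}p.
\]
So \eqref{hyp} holds once $\gamma_m$ is small enough. By Proposition~\ref{key}, periodic $W$-free subsets of $\Gamma^n$ have density at most $4k^3e^{-c'n}$, where $c'>0$ depends only on $\mathbf P$ and $p$.

Write $R=R_1\times\cdots\times R_n$, where each $R_\nu$ contains $\Z_p$. Let $A\subset R$ contain no nontrivial configuration. For $x\in\Gamma^n$, define
\[
\phi(x)=\Big(\sum_{t=1}^mu_tx_{\nu,t}\Big)_{\nu=1}^n\in R,\qquad\ell_s(x)=\sum_{\nu=1}^nx_{\nu,s}\in\Z\quad(s<m).
\]
By averaging, there exist $r\in R$ and a periodic set $B\subset\Gamma^n$ of density at least $(pn+1)^{1-m}|A|/|R|$ such that $r+\phi(B)\subset A$ and each $\ell_s$ is constant modulo $pn+1$ on $B$.

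We claim that $B$ is $W$-free. Suppose that $a\in(\supp W)^n$ is nonzero and that $x+\pi_ia\in B$ for all $i$. Let $n_t$ be the number of $\nu$ for which $a_\nu$ is the exponent of $H_t$. For $s<m$,
\[
\ell_s(\pi_sa)-\ell_s(\pi_{m+1}a)\ =\ n_s-\sum_{t>s}h_{ts}n_t.
\]
This integer is divisible by $pn+1$ and has modulus at most $pn$, so it is zero. By downward induction on $s$, the numbers $n_t$ are either all zero or all positive. Since $a\neq0$, they are all positive.

Define $y\in R^d$ by letting its $\nu$th component be $v_t$ when $a_\nu$ is the exponent of $H_t$, and $0$ when $a_\nu=0$. The points $z_i=r+\phi(x+\pi_ia)$ lie in $A$ and satisfy
\[
z_i-z_{m+1}\ =\ F_i(y)-F_{m+1}(y).
\]
They therefore form a configuration $\{x',x'+P_1(y),\ldots,x'+P_m(y)\}$. For each $t\leq m$, some component of $y$ equals $v_t$, and in that component $z_t$ differs from $z_{t+1},\ldots,z_{m+1}$. The configuration is thus nontrivial, a contradiction.

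We conclude that $|A|/|R|\leq4k^3(pn+1)^{m-1}e^{-c'n}$. The theorem follows with $c=c'/2$.
\end{proof}

\section{Moduli with large prime factors}\label{large}

In this section $p$ always denotes a prime, and $e_q(t)=e^{2\pi it/q}$. For functions on $\Z_q$, write $\norm f_2^2=\E_x|f(x)|^2$ and
\[
\Lambda(f_0,f_1,f_2)\ :=\ \E_{x,y\in\Z_q}f_0(x)f_1(x+y)f_2(x+y^2).
\]

\subsection{A smoothing estimate}

The following lemma adapts the argument of \cite{bc} to squarefree moduli.

\begin{lemma}\label{smooth}
Let $q$ be odd and squarefree, and let $f_0,f_1,f_2:\Z_q\to\C$. Suppose that $f_2$ is a linear combination of the characters $e_q(bx)$ with $b\in\Z_q^\times$. Then
\[
|\Lambda(f_0,f_1,f_2)|\ \leq\ \Big(\prod_{p\mid q}\sqrt2\,p^{-1/8}\Big)\norm{f_0}_2\norm{f_1}_2\norm{f_2}_2.
\]
\end{lemma}

\begin{proof}
Write $f_i(x)=\sum_aF_i(a)e_q(ax)$, and normalize so that $\sum_a|F_i(a)|^2=1$. For a unit $b$, completing the square gives
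\[
\E_ye_q(ay+by^2)=q^{-1/2}\epsilon(b)\,e_q(-a^2/4b),\qquad|\epsilon(b)|=1,
\]
where the division is in $\Z_q$. Absorbing $\epsilon(b)$ into $F_2(b)$, we have
\[
\Lambda(f_0,f_1,f_2)=q^{-1/2}\sum_{a\in\Z_q}\sum_{b\in\Z_q^\times}F_0(-a-b)F_1(a)F_2(b)\,e_q(-a^2/4b).
\]
Cauchy--Schwarz in the variable $a+b$ gives $|\Lambda|^2\leq q^{-1}\sum_{h\in\Z_q}|S_h|$, where
\begin{gather*}
S_h=\sum_{a,b}F_1(a)\overline{F_1(a-h)}\,F_2(b)\overline{F_2(b+h)}\,e_q(\varphi_h(a,b)),\\
\varphi_h(a,b)=\frac{(a-h)^2}{4(b+h)}-\frac{a^2}{4b}.
\end{gather*}
The sum is restricted to those $b$ for which $b$ and $b+h$ are units.

Fix a factorization $q=ur$, and consider those $h$ with $\gcd(h,q)=u$. Write $a=(a',a'')$ and $b=(b',b'')$ in $\Z_u\times\Z_r$. The phase $\varphi_h$ vanishes modulo $u$. Hence $e_q(\varphi_h)$ is a matrix indexed by $(a'',b'')$, and it is a tensor product of matrices $K_p$ over the primes $p\mid r$.

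Modulo such a prime, the coefficient of $a$ in $\varphi_h$ is $-h/(2(b+h))$, which is an injective function of $b$. So the inner product of two distinct columns of $K_p$ is an exponential sum whose phase is a nonconstant polynomial of degree at most $2$. Its modulus is at most $\sqrt p$. It follows that $\norm{K_p}^2\leq p+p^{3/2}\leq2p^{3/2}$, and therefore
\[
|S_h|\ \leq\ \Big(\prod_{p\mid r}\sqrt2\,p^{3/4}\Big)\sum_{a',b'}U_1(a',-h)\,U_2(b',h),
\]
where
\[
U_i(a',h)^2\ :=\ \sum_{a''}|F_i(a',a'')F_i(a',a''+h)|^2.
\]
Summing over all multiples $h$ of $u$ gives $\sum_hU_i(a',h)^2=\big(\sum_{a''}|F_i(a',a'')|^2\big)^2$. By Cauchy--Schwarz in $h$, the values of $h$ under consideration thus contribute at most $\prod_{p\mid r}\sqrt2\,p^{3/4}$ to $\sum_h|S_h|$. Summing over $r\mid q$, we conclude that
\[
|\Lambda|^2\ \leq\ q^{-1}\prod_{p\mid q}(1+\sqrt2\,p^{3/4})\ \leq\ \prod_{p\mid q}2p^{-1/4}.\qedhere
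\]
\end{proof}

\subsection{A power saving}

\begin{prop}\label{power}
If $q>1$ is squarefree and $\sum_{p\mid q}p^{-0.11}\leq1/4$, then $\delta(\Z_q)\leq q^{-1/100}$.
\end{prop}

\begin{proof}
The hypothesis forces $q$ to be odd. Suppose that $A\subset\Z_q$ has density greater than $q^{-1/100}$ and contains no nontrivial configuration.

Choose a divisor $u$ of $q$ and a class modulo $u$ so as to maximize $\alpha u^{-1/100}$, where $\alpha$ is the density of $A$ in that class. Put $r=q/u$. Comparison with $u=1$ gives $\alpha>r^{-1/100}$, and so $r>1$. By the Chinese remainder theorem, the part of $A$ in the chosen class becomes a set $A'\subset\Z_r$ of density $\alpha$. It contains no nontrivial configuration.

Let $f=1_{A'}/\alpha$. For $d\mid r$, let $f_d:\Z_d\to[0,\infty)$ be the function obtained by averaging $f$ over classes modulo $d$. It has mean $1$, and maximality gives $f_d\leq d^{1/100}$. Hence $\norm{f_d}_2\leq d^{1/200}$.

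Decompose $f=\sum_{d\mid r}f^{(d)}$ according to the exact order $d$ of the characters in its Fourier expansion. The function $f^{(d)}$ is defined modulo $d$, and $\norm{f^{(d)}}_2\leq\norm{f_d}_2$. Averaging over the components of $x$ and $y$ modulo $r/d$ shows that
\[
\Lambda(f,f,f^{(d)})\ =\ \Lambda(f_d,f_d,f^{(d)}),
\]
where the right-hand side is taken over $\Z_d$. This equals $1$ when $d=1$. For $d>1$ we apply Lemma~\ref{smooth}, noting that $1/8-3/200=0.11$. The result is
\[
|\Lambda(f,f,f)-1|\ \leq\ \prod_{p\mid r}(1+\sqrt2\,p^{-0.11})-1\ \leq\ e^{\sqrt2/4}-1\ <\ \frac12.
\]

However, $r$ is squarefree, so a configuration in $\Z_r$ fails to be nontrivial only if $y^2=y$. This equation has two solutions modulo each prime, and each solution $y$ contributes at most $r^{-1}\alpha^{-2}\leq r^{-0.98}$ to $\Lambda(f,f,f)$. Hence
\[
\Lambda(f,f,f)\ \leq\ \prod_{p\mid r}2p^{-0.98}\ \leq\ \frac12,
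\]
which is a contradiction.
\end{proof}

\section{Proofs of Theorem~\ref{main} and Corollary~\ref{allN}}\label{final}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $N$ be large and squarefree, and put $L=\log N$. Then $N$ has at most $2L$ prime factors. Let $q$ be the product of those exceeding $L^{10}$, so that
\[
\sum_{p\mid q}p^{-0.11}\ \leq\ 2L^{-0.1}\ \leq\ \frac14.
\]
If $q\geq N^{1/2}$, then \eqref{factor} and Proposition~\ref{power} give $\delta(\Z_N)\leq N^{-1/200}$, which is more than enough.

Otherwise, $N$ has at least $L/(20\log L)$ prime factors that are at most $L^{10}$. Set $K=(10\log L)^{30}$. By Lemma~\ref{sieve} with $P=L^{10}$, all but $L^{2/3+o(1)}$ of these primes are odd and satisfy $j(p)\leq K$. Hence there is a value $j\leq K$ such that the number $n$ of odd primes $p\mid N$ with $j(p)=j$ satisfies
\[
n\ \geq\ \frac L{30K\log L}.
\]
Let $N'$ be the product of these $n$ primes. Then $-j(j+1)$ is the square of a unit in $\Z_{N'}$. By \eqref{factor} and Theorem~\ref{rings},
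\[
\delta(\Z_N)\ \leq\ \delta(\Z_{N'})\ \leq\ 108(2L+1)\exp\Big(-\frac{cL}{30K^{10}\log L}\Big)\ <\ \exp\Big(-\frac L{(\log L)^{302}}\Big).
\]
This proves the first assertion.

If no prime factor of $N$ is congruent to $7$ modulo $8$, then $j(p)\leq3$ for every odd $p\mid N$. The same argument with $K=3$ gives $\delta(\Z_N)<\exp(-c'L/\log L)$ for an absolute constant $c'>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{allN}]
Write $N=N_1N_2$, where $N_1$ is the product of the primes that divide $N$ exactly once. Let $A\subset\Z_N$ contain no configuration $x,x+y,x+y^2$ with $y\neq0$.

Suppose first that $N_1\geq N^{1/2}$. The set $A$ contains no nontrivial configuration, so \eqref{factor} and Theorem~\ref{main} give
\[
\frac{|A|}N\ \leq\ \delta(\Z_{N_1})\ <\ \exp\Big(-\frac{\log N}{2(\log\log N)^{302}}\Big).
\]

Otherwise $N_2>N^{1/2}$. Write $N_2=\prod_pp^{k_p}$, where every $k_p\geq2$. Let $I$ be the ideal of $\Z_N$ generated by $N_1\prod_pp^{\lceil k_p/2\rceil}$. Then
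\[
|I|=\prod_pp^{\lfloor k_p/2\rfloor}\geq N_2^{1/3},
\]
and $y^2=0$ for every $y\in I$. Two distinct elements $x,x+y$ of $A$ in the same coset of $I$ would therefore give a forbidden configuration. Hence $|A|\leq N^{5/6}$.

In both cases \eqref{mainbound} fails with $C=303$, provided that $N$ is large.
\end{proof}

\end{document}
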